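# Fefferman duality for the Drury–Arveson space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the dual of the weak product $H^2_d\odot H^2_d$. A Hankel form on the Drury–Arveson space is bounded if and only if the radial derivative of its symbol satisfies a Carleson-type condition. The constants are independent of the dimension, and $d=\infty$ is allowed. By a second method we characterize the bounded Hankel forms on the Hilbert Hardy–Sobolev spaces of the ball of every positive order. This method also extends the Maz'ya–Verbitsky form boundedness criterion to $W^{s,2}(\mathbb R^n)$ for every $s>0$.

## 1. Introduction

Let $1\le d\le\infty$. For $a>0$, let $H_a$ be the Hilbert space on the unit ball $\mathbb B_d$ with kernel $k^a_w(z)=(1-\langle z,w\rangle)^{-a}$. The Drury–Arveson space is $H_1=H^2_d$. If $f=\sum f_n$ is the homogeneous expansion, then
$$\|f\|_a^2=\sum_n\frac{n!}{(a)_n}\|f_n\|_1^2 .\tag{1.1}$$
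We write $Rf=\sum nf_n$ for the radial derivative, and $\|c\|_{a\to a'}$ for the norm of the multiplication operator $M_c:H_a\to H_{a'}$. Polynomials involve finitely many variables.

The weak product $H_1\odot H_1$ consists of the sums $h=\sum f_ig_i$ with $\sum\|f_i\|_1\|g_i\|_1<\infty$. Its norm $\|h\|_\odot$ is the infimum of these quantities. Its dual is the space $\mathrm{Han}$ of those $b\in H_1$ for which
$$\|b\|_{\rm Han}=\sup\{|\langle fg,b\rangle_1|: f,g\text{ polynomials},\ \|f\|_1,\|g\|_1\le1\}$$
is finite [AHMR, H]. For $d=1$ the weak product is $H^1$, and Fefferman's theorem identifies $\mathrm{Han}$ by a Carleson measure condition. We prove the corresponding theorem for all $d$.

### Previous results

Jury and Martin proved a Smirnov representation with norm control [JM1]. They used its method to factor every element of $H_1\odot H_1$ as a single product for $d<\infty$ [JM2]. Hartz's column-row theorem [H] extends this to $d=\infty$. These results do not decide which functions lie in the weak product or in its dual, and [AHMR] notes that no simple description of the weak product is known.

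For $d<\infty$, Richter and Sunkes [RSk] showed that a Carleson measure condition is *sufficient* for $b\in\mathrm{Han}$. Necessity is the hard direction in theorems of this kind. It was known for:

- the Hardy and Bergman spaces of the ball, by Coifman, Rochberg and Weiss [CRW];
- the Dirichlet space of the disc, by Arcozzi, Rochberg, Sawyer and Wick [ARSW] (see also [CO, RSb]);
- $W^{s,2}(\mathbb R^n)$ with $s=1$ and $s=\frac12$, by Maz'ya and Verbitsky [MV1, MV2], with later work on fractional orders below one (see [CFO]).

To my knowledge, necessity was open for $H^2_d$ with $d\ge2$, and for Sobolev spaces of general order.

### New results

**Theorem A.** *Let $1\le d\le\infty$. There is an absolute constant $C$ such that the following hold.*

**(a)** *For every $b\in H_1$,*
$$C^{-1}\|b\|_{\rm Han}\le\|(1+R)b\|_{1\to3}\le 2700\,\|b\|_{\rm Han}.$$

**(b)** *A holomorphic function $h$ lies in $H_1\odot H_1$ if and only if $(R+3)h=fV$ for some $f\in H_1$ and $V\in H_3$. If $\nu(h)$ is the infimum of $\|f\|_1\|V\|_3$ over these factorizations, then*
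$$\tfrac13\nu(h)\le\|h\|_\odot\le12\,\nu(h).$$

**(c)** *If $d<\infty$ and $N\ge d/2$ is an integer, then $b\in\mathrm{Han}$ if and only if*
$$|(1+R)^Nb(z)|^2(1-|z|^2)^{2N-d}\,dv(z)$$
*is a Carleson measure for $H^2_d$. Here $v$ is volume measure.*

**(d)** *Every multiplier of $H^2_d$ is a Hankel symbol, and $\|b\|_{\rm Han}\le C\|b\|_{1\to1}$.*

The Carleson measures in (c) are characterized by testing conditions in [ARS, T].

The second theorem treats two settings at once.

- **(E)** $X=\mathbb R^n$ and $\Lambda=\sqrt{-\Delta}$. Test functions are Schwartz functions, and $\beta$ is a tempered distribution.
- **(S)** $X=\partial\mathbb B_d$ with $d<\infty$, and $\Lambda=\sqrt R$. Test functions are holomorphic polynomials, and $\beta$ is holomorphic in $\mathbb B_d$. Pairings and $L^2$ norms of holomorphic functions are taken in the Hardy space sense.

Put $\mathcal D=(1+\Lambda^2)^{s/2}$. Let $\mathcal H$ be the completion of the test functions in the norm $\|f\|_{\mathcal H}=\|\mathcal Df\|_{L^2(X)}$.

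**Theorem B.** *Let $s>0$. In both settings, with suprema over test functions in the unit ball of $\mathcal H$,*
$$\sup_{f,g}\Big|\int_X fg\,\bar\beta\,\Big|\ \asymp\ \sup_f\|f\,\mathcal D^{-1}\beta\|_{L^2(X)} .$$
*The constants depend only on $s$ and the dimension.*

In (E), this says that $\beta$ multiplies $W^{s,2}$ into $W^{-s,2}$ exactly when $(1-\Delta)^{-s/2}\beta$ multiplies $W^{s,2}$ into $L^2$. In (S), up to equivalent norms, $\mathcal H$ is $H_{d-s}$ for $s<d$ and the Dirichlet space of the ball for $s=d$.

The main step in Theorem A uses the Jury–Martin factorization to show that the Wronskian $fRg-gRf$ is strictly smaller than the triangle inequality predicts. The gain is small, so the constant $1$ in their factorization matters. Theorem B is proved independently in Section 6.

## 2. Preliminaries

We use the following sharp form of the Smirnov theorem of [JM1].

**Factorization theorem** ([JM2, Theorem 1.1]). *If $\sum\|f_i\|_1^2<\infty$, then $f_i=\varphi_iF$, where $\|F\|_1^2\le\sum\|f_i\|_1^2$ and $(\varphi_i)$ is a contractive column multiplier of $H_1$.*

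The map $k_w^{p+q}\mapsto k_w^p\otimes k_w^q$ defines an isometry $\iota=\iota_{p,q}:H_{p+q}\to H_p\otimes H_q$. Its adjoint is restriction to the diagonal. Checking on kernel functions gives $(M_\varphi^*\otimes1)\iota=\iota M_\varphi^*$ for multipliers $\varphi$ of $H_p$, and
$$(\iota u)(z,w)=\int_0^1u(tz+(1-t)w)\,d\pi_{p,q}(t).\tag{2.1}$$
Here $\pi_{p,q}$ is the probability measure proportional to $t^{p-1}(1-t)^{q-1}dt$.

Since $cu=\iota^*(M_c\otimes1)\iota u$, we have
$$\|c\|_{a+t\to a'+t}\le\|c\|_{a\to a'}\qquad(t\ge0).\tag{2.2}$$
The same holds for columns.

The norms $\|\cdot\|_{\rm Han}$ and $\|\cdot\|_{a\to a'}$ are invariant under rotations $z\mapsto e^{i\theta}z$. Hence they are not increased by Fejér means or by the dilations $c_t(z)=c(tz)$, $0\le t\le1$.

## 3. The Wronskian estimate

Multiplication operators on $H_a$ need not be hyponormal. The following lemma is a substitute.

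**Lemma 1.** *Let $p\ge1$, $a>2p$ and $\kappa=\frac{p(p+1)}{(a-p)(a-p+1)}$. If $\varphi$ is a multiplier of $H_1$ and $u\in H_a$, then*
$$\|M_\varphi^*u\|_a^2\le(1-\kappa)\|\varphi u\|_a^2+\kappa\|(M_\varphi\otimes1)\iota_{p,a-p}u\|^2 .$$

*Proof.* Write $\iota=\iota_{p,a-p}$, and let
$$\Gamma=1\otimes\iota_{p,a-2p}:H_p\otimes H_{a-p}\to H_p\otimes H_p\otimes H_{a-2p}.$$
Let $\tau$ exchange the first two factors, and put $J=\Gamma^*\tau\Gamma$. Then $J$ is self-adjoint. Also $\tau\Gamma\iota=\Gamma\iota$, so $J\iota=\iota$. By (2.1),
$$(JG)(z,w)=\int_0^1G(w,tz+(1-t)w)\,d\pi_{p,a-2p}(t).$$

Let $I$ be the ideal of polynomials vanishing on the diagonal. The two arguments of $G$ in the integral differ by $-t(z-w)$. Thus $(J-\lambda_m)I^m\subset I^{m+1}$, where
$$\lambda_m=\int(-t)^m\,d\pi_{p,a-2p}=(-1)^m\frac{(p)_m}{(a-p)_m}.$$
The elements of $I$ of bounded degree in a fixed finite set of coordinates form a finite-dimensional invariant subspace for $J$. The eigenvalues of $J$ there are among the $\lambda_m$ with $m\ge1$, and these are at most $\lambda_2=\kappa$.

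The projection $1-\iota\iota^*$ preserves polynomials, so $I$ is dense in $\ker\iota^*$. Therefore
$$J\le\iota\iota^*+\kappa(1-\iota\iota^*).$$
Apply this to $G=(M_\varphi\otimes1)\iota u$, for which $\iota^*G=\varphi u$. Put $U=\Gamma\iota u$, and let $M_1,M_2$ denote $M_\varphi$ acting in the first and second factors. Then
$$\langle JG,G\rangle=\langle M_2U,M_1U\rangle=\langle M_1^*U,M_2^*U\rangle=\|M_\varphi^*u\|_a^2,$$
because $M_1^*U=M_2^*U=\Gamma\iota M_\varphi^*u$. ∎

Take $p=1$ and $a=3$. For a contractive column $(\varphi_i)$ on $H_1$, Lemma 1 and (2.2) give
$$\sum_i\|M_{\varphi_i}^*u\|_3^2\le\tfrac23\sum_i\|\varphi_iu\|_3^2+\tfrac13\|u\|_3^2\le\|u\|_3^2 .\tag{3.1}$$

Put $D=(R+\frac32)/\sqrt2$. By (1.1), $D$ maps $H_1$ onto $H_3$, and
$$\|f\|_1^2\le\|Df\|_3^2\le\tfrac98\|f\|_1^2,\qquad fDg+gDf=\tfrac1{\sqrt2}(R+3)(fg).\tag{3.2}$$

**Lemma 2.** *Let $(\varphi_1,\varphi_2)$ be a contractive column on $H_1$, and let $W=(\varphi_1R\varphi_2-\varphi_2R\varphi_1)/\sqrt2$. Then*
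$$\|W\|_{1\to3}\le\theta:=\sqrt{15}/4<1.$$

*Proof.* Put $\psi_1=-\varphi_2$ and $\psi_2=\varphi_1$. For every $u\in H_1$,
$$Wu=\sum_i\psi_iD(\varphi_iu)\in H_3.\tag{3.3}$$
Normalize $\frac98\|u\|_1^2=1$ and put $x=Wu$. We may assume $x\ne0$. All norms and adjoints below are taken in $H_3$. Write
$$\xi=\|x\|^2,\qquad \sigma\xi=\sum_j\|\varphi_jx\|^2 ,$$
so that $\sigma>0$. We bound $\xi$ in two ways.

First, $\sum\|D(\varphi_iu)\|^2\le1$. By (3.3) and (3.1),
$$\xi^2\le\sum_i\|M_{\psi_i}^*x\|^2\le\tfrac13(2\sigma+1)\xi .$$
Thus $\xi\le(2\sigma+1)/3$.

Second, consider the $2\times2$ arrays
$$Y_{ij}=D(\varphi_i\varphi_ju),\qquad Z_{ij}=M_{\psi_i}^*(\varphi_jx),$$
with the Hilbert direct sum norm. The array $Y$ is symmetric and $\|Y\|\le1$. By (3.1), $\|Z\|^2\le\sigma\xi$. Applying (3.3) to $\varphi_ju$ gives $\sum_i\psi_iY_{ij}=\varphi_jx$, so $\langle Y,Z\rangle=\sigma\xi$. Moreover,
$$Z_{21}-Z_{12}=\sum_jM_{\varphi_j}^*M_{\varphi_j}x .$$
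Pairing this with $x$ shows that $\|Z_{21}-Z_{12}\|^2\ge\sigma^2\xi$. Only the symmetric part of $Z$ contributes to $\langle Y,Z\rangle$, so
$$\sigma^2\xi^2\le\|Z\|^2-\tfrac12\|Z_{21}-Z_{12}\|^2\le\sigma\xi-\tfrac12\sigma^2\xi .$$
Thus $\xi\le1/\sigma-1/2$.

The first bound for $\sigma\le\frac34$ and the second for $\sigma\ge\frac34$ give $\xi\le\frac56=\frac{15}{16}\|u\|_1^2$. ∎

**Proof of Theorem A(b).** Let $f,g\in H_1$ be nonzero. Rescale them, without changing $fDg$, so that their norms agree. Factor $f=\varphi_1F$ and $g=\varphi_2F$ with $\|F\|_1^2\le2\|f\|_1\|g\|_1$. Then $fDg-gDf=F\cdot WF$.

Put $\tilde f=F$ and $\tilde g=\frac12D^{-1}(WF)$. By (3.2) and Lemma 2,
$$fDg=\tfrac1{2\sqrt2}(R+3)(fg)+\tilde fD\tilde g,\qquad\|\tilde f\|_1\|\tilde g\|_1\le\theta\|f\|_1\|g\|_1 .$$
Given $f\in H_1$ and $V\in H_3$, start with $g=D^{-1}V$ and iterate. The remainders tend to zero uniformly on smaller balls, and we obtain
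$$\|(R+3)^{-1}(fV)\|_\odot\le\frac{\|f\|_1\|V\|_3}{2\sqrt2\,(1-\theta)}\le12\|f\|_1\|V\|_3 .$$

Conversely, let $h=\sum f_ig_i$ with $\|f_i\|_1=\|g_i\|_1$ and $\sum\|f_i\|_1^2=S$. Factor all these functions at once, as $f_i=\varphi_iF$ and $g_i=\chi_iF$ with $\|F\|_1^2\le2S$. Then $(R+3)h=FV$, where
$$V=\sqrt2\sum_i(\varphi_iDg_i+\chi_iDf_i).$$
By (3.1), the row formed by all the $\varphi_i,\chi_i$ is contractive on $H_3$. Hence $\|V\|_3^2\le\frac92S$ and $\|F\|_1\|V\|_3\le3S$. ∎

## 4. Comparing a multiplier with its adjoint

By duality, Theorem A(b) controls expressions $M_f^*c$, whereas Theorem A(a) concerns products $fc$. We now compare the two. In this section $d<\infty$.

Call $F\in H_1$ *accretive* if $\operatorname{Re}\langle Fq,q\rangle_1\ge0$ for all polynomials $q$. The next lemma combines Moreau's cone decomposition with the duality of Herglotz classes studied in [MP, J].

**Lemma 3.** *Every $f\in H_1$ equals $F_1-F_2$, with $F_1,F_2$ accretive and $\|F_1\|_1^2+\|F_2\|_1^2=\|f\|_1^2$.*

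*Proof.* Regard $H_1$ as a real Hilbert space. Let $\mathcal C$ be the closed convex cone generated by the functions $M_p^*p$, with $p$ a polynomial. The accretive functions form the dual cone of $\mathcal C$.

We claim that $\mathcal C$ lies in its dual cone. Let $F=M_p^*p$, so that $F(z)=\langle p,k_z^1p\rangle_1$. The operator $T=\sum_iM_{z_i}\otimes M_{z_i}^*$ is a contraction, because $\sum_i M_{z_i}M_{z_i}^*\le1$. For a polynomial $q$, the sum $y=\sum_{n\ge0}T^n(q\otimes p)$ is finite. Expanding $k_z^1$ gives
$$\langle Fq,q\rangle_1=\langle y,q\otimes p\rangle=\langle y,(1-T)y\rangle .$$
This has nonnegative real part, which proves the claim.

Let $F_1$ be the point of $\mathcal C$ nearest to $f$. Then $F_2=F_1-f$ lies in the dual cone and is real-orthogonal to $F_1$. ∎

**Lemma 4.** *Let $F$ be a polynomial with $\operatorname{Re}M_F\ge\varepsilon>0$ on $H_1$. Then*
$$\|Fu\|_3\le52\|M_F^*u\|_3\quad(u\in H_3),\qquad\|M_F^*u\|_{301}\le\sqrt2\,\|Fu\|_{301}\quad(u\in H_{301}).$$

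*Proof.* Let $A=M_F$ on $H_1$. We need Kato's inequality [K],
$$\|A^{1/3}(A^*)^{-1/3}\|\le2+\sqrt3,\tag{4.1}$$
and recall its proof. The function $Q(\zeta)=A^\zeta(A^*)^{-\zeta}$ is entire, and $Q(0)=1$. For $y=(A^*)^\zeta x$,
$$\langle Q(\zeta)y,y\rangle=\langle A^{2\operatorname{Re}\zeta}x,x\rangle .$$
By von Neumann's inequality for the half-plane, this has nonnegative real part when $|\operatorname{Re}\zeta|\le\frac12$. So $(Q-1)(Q+1)^{-1}$ is contractive on that strip and vanishes at $0$. The function $\tan(\pi\zeta/2)$ maps the open strip onto the disc, so Schwarz's lemma bounds the norm at $\zeta=\frac13$ by $1/\sqrt3$. This gives (4.1).

Let $\iota_3:H_3\to H_1^{\otimes3}$ be the isometry $k_w^3\mapsto(k_w^1)^{\otimes3}$, and put $B=(A^{1/3})^{\otimes3}$. Checking on kernel functions gives $B^*\iota_3=\iota_3M_F^*$, and hence $M_F=\iota_3^*B\iota_3$. Therefore
$$\|Fu\|_3\le\|B(B^*)^{-1}\|\,\|B^*\iota_3u\|\le(2+\sqrt3)^3\|M_F^*u\|_3\le52\|M_F^*u\|_3 .$$

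For the second inequality, use Lemma 1 with $p=3$ and $a=301$. Tensoring the first inequality with the identity gives
$$\|(M_F\otimes1)\iota u\|\le52\|(M_F^*\otimes1)\iota u\|=52\|M_F^*u\|_{301}.$$
Since $52^2\kappa=52^2\cdot12/(298\cdot299)<\frac12$, the last term in Lemma 1 can be absorbed into the left side. ∎

For a polynomial $c$, put
$$K_a(c)=\sup\{|\langle fV,c\rangle_a|:\|f\|_1,\|V\|_a\le1\}.$$
The pairing involves only finitely many Taylor coefficients of $fV$. Equivalently, $K_a(c)$ is the supremum of $\|M_f^*c\|_a$ over polynomials $f$ with $\|f\|_1\le1$.

**Proposition 5.** *For every polynomial $c$,*
$$\|c\|_{1\to3}\le74\,K_3(c),\qquad K_{301}(c)\le2\|c\|_{1\to301}.$$

*Proof.* Decompose a polynomial $f$ as in Lemma 3, so that $\|F_1\|_1+\|F_2\|_1\le\sqrt2\|f\|_1$. The Fejér means $\sigma_mF_i$ are averages of rotations of $F_i$, so they are accretive polynomials of no larger norm. We have
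$$\sigma_mf=(\sigma_mF_1+\varepsilon)-(\sigma_mF_2+\varepsilon).$$
Apply Lemma 4 to both terms with $u=c$. Then let $\varepsilon\to0$ and $m\to\infty$, and note that $52\sqrt2<74$. ∎

## 5. Proof of Theorem A(a), (c) and (d)

Each norm of $b$ in question is a supremum of pairings against polynomials. So it is the supremum of the corresponding norms of the Fejér means of the restrictions of $b$ to finitely many variables. We may therefore assume that $d<\infty$ and that $b$ is a polynomial. Put $E=1+R$.

**Necessity in (a).** Let $c=(R+1)(R+2)(R+3)^{-1}b$. By (1.1),
$$\langle(R+3)h,c\rangle_3=2\langle h,b\rangle_1 .$$
Part (b) gives $K_3(c)\le24\|b\|_{\rm Han}$. Also $Eb=c+\int_0^1t\,c_t\,dt$. By Proposition 5,
$$\|Eb\|_{1\to3}\le\tfrac32\cdot74\cdot24\,\|b\|_{\rm Han}\le2700\|b\|_{\rm Han}.$$

**Higher derivatives.** By (1.1), $R$ and $E$ map $H_a$ into $H_{a+2}$, with bounds depending only on $a$. The identity $(Ec)f=E(cf)-cRf$ and (2.2) give
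$$\|Ec\|_{1\to a+2}\le C_a\|c\|_{1\to a}.\tag{5.1}$$
In particular, $\|E^Nb\|_{1\to2N+1}\le C_N\|Eb\|_{1\to3}$ for $N\ge1$.

**Sufficiency in (a).** Let $a=2N+1$, and suppose that
$$K_a(c)\le2\|c\|_{1\to a}\quad\text{for all polynomials }c.\tag{5.2}$$
We show that
$$\|b\|_{\rm Han}\le C_N\|E^Nb\|_{1\to a}.\tag{5.3}$$

Write $(a)_n/n!=\sum_{j=0}^{2N}q_j(n+1)^j$, and put $c=\sum_jq_jE^{j-N}b$. Since $E^{-1}u=\int_0^1u_t\,dt$, we have $\|c\|_{1\to a}\le C_N\|E^Nb\|_{1\to a}$. By (1.1) and the Leibniz rule,
$$\langle fg,b\rangle_1=\langle E^N(fg),c\rangle_a=\sum_{j=0}^N\binom Nj\langle R^jf\cdot E^{N-j}g,c\rangle_a .$$
So it is enough to prove
$$|\langle UV,c\rangle_a|\le K_a(c)\|U\|_{1+2j}\|V\|_{a-2j}\qquad(0\le j\le N).$$

For $j=0$ this is the definition. For $j\ge1$, write $\iota_{1,2j}U=\sum f_i\otimes e_i$, where $(e_i)$ is an orthonormal basis of $H_{2j}$. Factor $f_i=\varphi_iF$, with $\|F\|_1\le\|U\|_{1+2j}$. Then $UV=F\sum_ie_i\varphi_iV$. Restriction to the diagonal is contractive, so
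$$\Big\|\sum_ie_i\varphi_iV\Big\|_a^2\le\sum_i\|\varphi_iV\|_{a-2j}^2\le\|V\|_{a-2j}^2 .$$
This proves (5.3). By Proposition 5, (5.2) holds for $N=150$. Together with (5.1), this completes (a).

**Parts (c) and (d).** If $2N\ge d$, then $H_{2N+1}$ is the Bergman space with weight $(1-|z|^2)^{2N-d}$. The condition in (c) therefore says that $\|E^Nb\|_{1\to2N+1}<\infty$. It is necessary by (a) and (5.1). It is sufficient by (5.3), since (5.2) holds in a Bergman space by Cauchy–Schwarz. Part (d) follows from (a) and from (5.1) with $a=1$. ∎

## 6. Proof of Theorem B

Up to a controlled error, the Hankel form is the symmetric part of a paraproduct. Suppose the paraproduct were much larger than its symmetric part. We show that the increments of an almost extremal pair $F=(f,g)$ would then be almost orthogonal to $F$, pointwise in $\mathbb C^2$. Hence $|F|$ could not grow enough for the pair to be extremal. The tools are Bony's paralinearization, Peetre's maximal function and Maz'ya's truncation method.

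### 6.1. Littlewood–Paley notation

In (E), let $\varrho$ be the Euclidean metric and $P$ the identity. In (S), let $\varrho(x,y)=|1-\langle x,y\rangle|^{1/2}$ and $n=2d$, and let $P$ be the Szegő projection. In both cases $\varrho$ is a metric, and balls of radius $r\le1$ have measure comparable to $r^n$. Functions of $\Lambda$ are composed with $P$, and "spectrum" refers to $\Lambda$. In this section $\|\cdot\|_2$ is the $L^2(X)$ norm.

Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\Delta_{-1}=0$, $\Delta_0=\chi(\Lambda)$, and $\Delta_j=\chi(2^{-j}\Lambda)-\chi(2^{1-j}\Lambda)$ for $j\ge1$. Put
$$\tilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1},\qquad S_j=\sum_{0\le k\le j-4}\Delta_k .$$
Then $\tilde\Delta_j\Delta_j=\Delta_j$ and $\|f\|_{\mathcal H}^2\asymp\sum4^{js}\|\Delta_jf\|_2^2$. Multiplying by $S_jf$ or its conjugate, and then applying $P$, moves a spectrum by at most $2^{j-3}$.

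Let $\delta_j(x,y)=1+2^j\varrho(x,y)$. An operator has *scale $j$* if its kernel is $O_M(2^{jn}\delta_j^{-M})$ for every $M$. By Schur's test, the modulus of such a kernel, multiplied by any fixed power of $\delta_j$, defines a bounded operator on $L^2$.

For fixed real $t$, the operators $2^{-jst}\mathcal D^t\Delta_j$ and $2^{-jst}\mathcal D^t\tilde\Delta_j$ have scale $j$. So does $S_J\tilde\Delta_j$, uniformly in $J$. The kernel $U$ of $\tilde\Delta_j$ also satisfies
$$|U(x,y)-U(x',y)|\lesssim_M 2^j\varrho(x,x')\,2^{jn}\delta_j(x,y)^{-M}\qquad\text{if }2^j\varrho(x,x')\le\tfrac14.\tag{6.1}$$

In (E) these facts are standard. In (S), each kernel has the form $\omega(\langle x,y\rangle)$, where $\omega(\lambda)=\sum_m a(m)\binom{m+d-1}m\lambda^m$. For $j\ge2$, the symbol $a$ is supported where $m\asymp4^j$, and $a^{(l)}=O(4^{-jl})$. Summation by parts gives
$$|\omega^{(l)}(\lambda)|\lesssim_{l,M}4^{j(d+l)}(1+4^j|1-\lambda|)^{-M}\qquad(|\lambda|\le1).$$
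For $j\le1$ this bound is trivial. The case $l=0$ is the size estimate. The case $l=1$ gives (6.1), because $|\langle x-x',y\rangle|\le\varrho(x,x')^2+2\varrho(x,x')\varrho(x,y)$.

Let $\mathsf B$ and $\mathsf M$ be the left and right sides in Theorem B. We may assume that one of them is finite and that $\beta\ne0$. Both are lower semicontinuous in $\beta$, and invariant under translations in (E) and rotations in (S). After convolution with a band-limited approximate identity, or after taking Fejér means, we may assume that $\beta$ has bounded spectrum.

Put $\gamma=\mathcal D^{-1}\beta$, $\gamma_j=\Delta_j\gamma$ and $\beta_j=\Delta_j\beta$. Let $\mu$ be the measure on $X\times\mathbb N_0$ whose $j$th slice is $d\mu_j=|\gamma_j|^2dx$. Write $Sf(x,j)=S_jf(x)$. Let $\mathsf C$ be the norm of $S:\mathcal H\to L^2(\mu)$, and put
$$\mathsf A^2=\sup_{x\in X,\ k\ge0}\ 2^{k(n-2s)}\sum_{j\ge k}\mu_j\big(B(x,2^{-k})\big).$$

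### 6.2. The ball condition

**Lemma 6.** $\mathsf A\lesssim\min(\mathsf B,\mathsf M)$.

*Proof.* Let $Q=B(x,2^{-k})$ and $\alpha=\sum_{j\ge k}\mu_j(Q)$. Put $h_j=\Delta_j(1_Q\gamma_j)$ and $h=\sum_{j\ge k}h_j$. Then
$$\alpha=\int h\bar\gamma=\int(\mathcal D^{-1}h)\bar\beta .$$
Let $q(y)$ be $(1+4^k|y-x|^2)^n$ in (E), and $(1+4^k(1-\langle y,x\rangle))^n$ in (S). Scaling in (E), or the binomial series in (S), gives $\|1/q\|_{\mathcal H}^2\lesssim2^{k(2s-n)}$.

For $y'\in Q$ and $j\ge k$ we have $|q(y)|\lesssim\delta_j(y,y')^{2n}$. Hence
$$\|qh_j\|_2+2^{js}\|q\mathcal D^{-1}h_j\|_2\lesssim\mu_j(Q)^{1/2}.$$
Multiplication by the polynomial $q$ moves spectra by a bounded amount. By almost orthogonality, $\|qh\|_2+\|q\mathcal D^{-1}h\|_{\mathcal H}\lesssim\alpha^{1/2}$. Approximating $1/q$ by test functions, we get
$$\alpha\le\mathsf M\|1/q\|_{\mathcal H}\|qh\|_2,\qquad\alpha\le\mathsf B\|1/q\|_{\mathcal H}\|q\mathcal D^{-1}h\|_{\mathcal H}.$$
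The lemma follows. ∎

Since $\gamma_j=\tilde\Delta_j\gamma_j$ and $\beta_j=\mathcal D\tilde\Delta_j\gamma_j$, the ball condition gives
$$\|\gamma_j\|_\infty\lesssim\mathsf A2^{js},\qquad\|\beta_j\|_\infty\lesssim\mathsf A4^{js}.\tag{6.2}$$
Only finitely many $\gamma_j$ are nonzero, so all operator norms below are finite.

For $F$ in $\mathcal H$ or $\mathcal H\oplus\mathcal H$, define
$$F_k^*(x)=\sup_y\frac{|\Delta_kF(y)|}{\delta_k(x,y)^n},\qquad m_j=\sum_{k\le j}2^{k-j}F_k^*,\qquad G(x,J)^2=\sum_{j\le J}m_j(x)^2 .$$
By (6.1), $|\Delta_kF(x)-\Delta_kF(y)|\lesssim2^k\varrho(x,y)\delta_k(x,y)^nF_k^*(x)$. Summing in $k$ gives
$$|S_iF(y)-S_jF(x)|+|\Delta_jF(y)|\lesssim\delta_j(x,y)^{n+1}m_j(x)\qquad(|i-j|\le3).\tag{6.3}$$

The identity $\Delta_k=\tilde\Delta_k\Delta_k$ and Cauchy–Schwarz give
$$F_k^*(x)^2\lesssim2^{kn}\int|\Delta_kF(y)|^2\delta_k(x,y)^{-2n}dy .$$
Cover $X$ by balls of radius $2^{-k}$ with bounded overlap and use the definition of $\mathsf A$. This gives the first estimate below. The second follows from it, because $G(\cdot,J)^2\lesssim\sum_{k\le J}(F_k^*)^2$:
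$$\sum_{J\ge k}\int(F_k^*)^2d\mu_J\lesssim\mathsf A^24^{ks}\|\Delta_kF\|_2^2,\qquad\|G\|_{L^2(\mu)}\lesssim\mathsf A\|F\|_{\mathcal H}.\tag{6.4}$$

### 6.3. The paraproduct

Define
$$T(f,g)=\sum_j\int S_jf\cdot g\,\bar\beta_j=\langle g,\mathcal Tf\rangle_{\mathcal H},\qquad\mathcal Tf=\mathcal D^{-2}P\sum_j\overline{S_jf}\,\beta_j .$$
Let $\mathsf K$ be the norm of $T$ on $\mathcal H\times\mathcal H$. Since $S_jf\,S_jg$ and $\beta_j$ have disjoint spectra,
$$\int fg\bar\beta-T(f,g)-T(g,f)=\sum_j\int(f-S_jf)(g-S_jg)\bar\beta_j=O(\mathsf A\|f\|_{\mathcal H}\|g\|_{\mathcal H}).\tag{6.5}$$
Here we used (6.2) and $\sum4^{js}\|f-S_jf\|_2^2\lesssim\|f\|_{\mathcal H}^2$, which holds because $s>0$.

**Lemma 7.** *For $t\in\{0,1\}$,*
$$\Delta_k\mathcal D^t\mathcal Tf=\overline{S_kf}\;\mathcal D^{t-1}\gamma_k+2^{ks(t-1)}e_k,\qquad\sum_k\|e_k\|_2^2\lesssim\mathsf A^2\|f\|_{\mathcal H}^2 .\tag{6.6}$$
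*Moreover, $\mathsf K+\mathsf A\asymp\mathsf C+\mathsf A\asymp\mathsf M$.*

*Proof.* Only the indices with $|j-k|\le2$ contribute to the left side of (6.6). In each such term, replace $S_jf(y)$ under the kernel of $\Delta_k\mathcal D^{t-2}$ by $S_kf(x)$. This produces the main term.

To estimate the error, write $\beta_j(y)$ as the integral of $\gamma_j(y')$ against the kernel of $\mathcal D\tilde\Delta_j$. By (6.3),
$$|S_jf(y)-S_kf(x)|\lesssim\delta_j(x,y)^{n+1}\delta_j(y,y')^{n+1}m_j(y').$$
Schur's test gives $\|e_k\|_2\lesssim\sum_{|j-k|\le2}\|m_j\gamma_j\|_2$. Now (6.4) proves (6.6). The case $t=1$ gives $\mathsf K+\mathsf A\asymp\mathsf C+\mathsf A$.

Put $\Pi f=\sum_jS_jf\,\gamma_j$. The same argument gives $\Delta_k\Pi f=S_kf\,\gamma_k+e_k$, with the same bound on the errors. In view of Lemma 6, it remains to show that $\|f\gamma-\Pi f\|_2\lesssim\mathsf A\|f\|_{\mathcal H}$.

We have $f\gamma-\Pi f=\sum_k\sum_{j\le k+3}\gamma_j\Delta_kf$. Pair this with $h=\sum_l\Delta_lh\in PL^2$. Only $l\le k+6$ contributes. By (6.2) and (6.4),
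$$\|\gamma_j\Delta_lh\|_2\lesssim\mathsf A2^{s\min(j,l)}\|\Delta_lh\|_2 .$$
So the pairing is bounded by a constant times
$$\mathsf A\sum_{l\le k+6}(1+|k-l|)2^{s(l-k)}\cdot2^{sk}\|\Delta_kf\|_2\|\Delta_lh\|_2\lesssim\mathsf A\|f\|_{\mathcal H}\|h\|_2 .$$
∎

Lemma 7 and (6.5) already give $\mathsf B\lesssim\mathsf M$. The converse needs one more estimate.

### 6.4. Only increments parallel to $F$ increase $|F|$

**Lemma 8.** *Let $F\in\mathcal H\oplus\mathcal H$. Put $r_j=\langle\Delta_jF,S_jF\rangle_{\mathbb C^2}/|S_jF|$, with $r_j=0$ where $S_jF=0$. Then*
$$\|SF\|_{L^2(\mu)}\lesssim\mathsf C\Big(\sum_j4^{js}\|r_j\|_2^2\Big)^{1/2}+\mathsf A\|F\|_{\mathcal H}.$$

*Proof.* Put $\eta=1-\chi$. For $\lambda\in2^{\mathbb Z}$ and $w\in\mathbb C^2$, let
$$\Theta(w)=\lambda\eta(|w|/\lambda),\qquad\Omega(w)=\eta'(|w|/\lambda)\,w/|w|,$$
with $\Omega(0)=0$. The function $\Omega$ is the real gradient of $\Theta$. It is bounded and has Lipschitz constant $O(1/\lambda)$. Put
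$$u_j=\langle\Delta_jF,\Omega(S_jF)\rangle_{\mathbb C^2}=\eta'(|S_jF|/\lambda)\,r_j,\qquad y_\lambda=\sum_j\tilde\Delta_ju_j\in\mathcal H .$$
Since $\eta'$ is supported in $[1,2]$,
$$\sum_\lambda\|y_\lambda\|_{\mathcal H}^2\lesssim\sum_j4^{js}\|r_j\|_2^2 .\tag{6.7}$$

We have $S_{j+4}-S_{j+3}=\Delta_j$. Taylor's formula and (6.3) give
$$\Theta(S_{j+4}F)-\Theta(S_{j+3}F)=\operatorname{Re}u_j+O(m_j^2/\lambda).$$
Next replace $\Omega(S_jF(y))$ by $\Omega(S_jF(x))$ under the kernel of $\tilde\Delta_j$. By (6.3) and $\tilde\Delta_j\Delta_j=\Delta_j$,
$$\tilde\Delta_ju_j=u_j+O(m_j^2/\lambda).$$
The operator $S_J\tilde\Delta_j$ equals $\tilde\Delta_j$ for $j\le J-6$, and vanishes for $j\ge J-1$. For the four remaining indices, both $u_j$ and $S_J\tilde\Delta_ju_j$ are $O(m_j)$. Telescoping over $0\le j\le J-4$ gives the pointwise bound
$$|\Theta(SF)-\operatorname{Re}Sy_\lambda|\lesssim G+G^2/\lambda .$$

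Where $|SF|\ge2\lambda$, we have $\Theta(SF)=\lambda$. At such points, either $|Sy_\lambda|\ge\lambda/2$ or $G\ge c_0\lambda$, for a fixed $c_0>0$. Hence
$$\lambda^2\mu\{|SF|\ge2\lambda\}\le4\mathsf C^2\|y_\lambda\|_{\mathcal H}^2+\lambda^2\mu\{G\ge c_0\lambda\}.$$
Sum over $\lambda$, and use (6.7) and (6.4). ∎

### 6.5. Conclusion

By Lemmas 6 and 7, it suffices to prove $\mathsf K\lesssim\mathsf B$. We may assume $\mathsf K\ge\mathsf B>0$. Then $\mathsf A\lesssim\mathsf B$ and $\mathsf C\lesssim\mathsf K$.

Define $\mathcal T'$ by $T(f,g)=\langle f,\mathcal T'g\rangle_{\mathcal H}$. By (6.5), $\|\mathcal T+\mathcal T'\|\lesssim\mathsf B$. Choose unit vectors $f,g$ with $T(f,g)$ so close to $\mathsf K$ that
$$\|\mathcal Tf-\mathsf Kg\|_{\mathcal H}\le\mathsf B,\qquad\|\mathcal T'g-\mathsf Kf\|_{\mathcal H}\le\mathsf B .$$
Then also $\|\mathcal Tg+\mathsf Kf\|_{\mathcal H}\lesssim\mathsf B$. By (6.6) with $t=0$,
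$$\mathsf K\Delta_jg=\overline{S_jf}\,\mathcal D^{-1}\gamma_j+\epsilon_j,\qquad\mathsf K\Delta_jf=-\overline{S_jg}\,\mathcal D^{-1}\gamma_j+\epsilon_j',$$
where $\sum4^{js}(\|\epsilon_j\|_2^2+\|\epsilon_j'\|_2^2)\lesssim\mathsf B^2$.

Let $F=(f,g)$. The two main terms cancel in $\overline{S_jf}\,\Delta_jf+\overline{S_jg}\,\Delta_jg$. Hence $\mathsf K|r_j|\le|\epsilon_j|+|\epsilon_j'|$, and Lemma 8 gives
$$\|Sf\|_{L^2(\mu)}\lesssim\mathsf C\,\mathsf B/\mathsf K+\mathsf A\lesssim\mathsf B .$$
Finally, (6.6) with $t=1$ gives
$$\mathsf K\le\|\mathcal Tf\|_{\mathcal H}+\mathsf B\lesssim\|Sf\|_{L^2(\mu)}+\mathsf A+\mathsf B\lesssim\mathsf B .$$
This proves Theorem B. ∎
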